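\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\pw}{{\rm pw}}
\newcommand{\Lc}{\Lambda_{\rm c}}
\newcommand{\trb}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\nl}[1]{\|#1\|_{\ell^2}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\app}{app}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}

\title{Weighted stabilization-free HHO a posteriori error control\\ and instance optimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

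\begin{document}
\maketitle

\begin{abstract}
The stabilization-free residual estimator of Bertrand, Carstensen, Gr\"a\ss le, and Tran for the hybrid high-order (HHO) method is equivalent to the energy error up to data oscillations. This paper localizes that equivalence. On any shape-regular simplicial mesh and for any degree $k\ge1$, the error indicators are equivalent to the elementwise best-approximation errors in all $\ell^2$ norms with slowly varying weights. A variant covers $k=0$. As a consequence, the adaptive HHO method with D\"orfler marking converges linearly and is instance optimal, hence rate optimal. This holds for every degree $k\ge0$, every dimension $n\ge2$, and every bulk parameter $0<\theta<1$, with neither a large stabilization parameter nor a fine initial mesh.

\medskip\noindent\textbf{Keywords} hybrid high-order $\cdot$ a posteriori $\cdot$ stabilization-free $\cdot$ adaptive mesh refinement $\cdot$ instance optimality $\cdot$ multilevel frames
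\end{abstract}

\section{Introduction}
Hybrid high-order methods \cite{DEL,DD} couple polynomial unknowns on cells and facets through a reconstruction and a stabilization. This paper studies their error indicators and the resulting adaptive algorithm for the Poisson model problem $-\Delta u=f$ with $u\in H^1_0(\Omega)$ and $f\in L^2(\Omega)$.

\subsection{Known a posteriori error control}
Let $Ru_h$ be the reconstruction, of piecewise degree $k+1$, of the HHO solution on a simplicial mesh $\T$. Bertrand, Carstensen, Gr\"a\ss le, and Tran \cite{BCGT} introduce the indicators
\begin{equation}\label{eq:eta}
\eta(T)^2:=h_T^2\|f+\Delta Ru_h\|_T^2+h_T\sum_{F\in\F(T)}\|[\nabla_\pw Ru_h]_F\|_F^2 ,
\end{equation}
where only the tangential component of the gradient enters on boundary facets. Their main result \cite[Theorem 2]{BCGT} for $n=2,3$ provides the global equivalence
\begin{equation}\label{eq:known}
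\err(\T):=\trb{u-Ru_h}_\pw+\osc(\T)\approx\eta(\T)
\end{equation}
with the data oscillation $\osc(\T)$ and without any stabilization term. Later work by Dong and Ern \cite{DE} and by Chaumont-Frelet \cite{CF} addresses the dependence of such estimates on the polynomial degree.

The experiments in \cite{BCGT} display optimal rates for D\"orfler marking with $\theta=1/2$, but no proof for $k\ge1$ seems to be known. The discrete spaces are not nested and the stabilization carries a negative power of the mesh-size. Both facts obstruct the axioms of adaptivity \cite{CFPP}. Contraction for interior penalty and virtual element schemes is known for sufficiently large penalty parameters \cite{BN,BCNVV}. Without that restriction, \cite{KG,CT} prove plain convergence of adaptive discontinuous Galerkin and HHO schemes.

Even for conforming elements, rate optimality for all $\theta<1$ is a recent result of Diening and Storn \cite{DS}, as is rate optimality of the standard maximum marking by Li \cite{Li}. The stronger property of instance optimality is known in 2D for a modified maximum marking with conforming \cite{DKS} and Crouzeix--Raviart elements \cite{KS}.

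\subsection{Weighted error control and instance optimality}
The classical local efficiency bounds $\eta(T)$ by the error near $T$, which depends on the entire mesh. This paper compares $\eta(T)$ instead with
\begin{equation}\label{eq:e}
e(T)^2:=\min_{p\in P_{k+1}(T)}\|\nabla(u-p)\|_T^2+\osc(T)^2 ,
\end{equation}
which depends only on $u$, $f$, and the simplex $T$. Theorem~\ref{thm:weighted} establishes, for $k\ge1$,
\begin{equation}\label{eq:intro}
\sum_{T\in\T}W_T^2\,\eta(T)^2\approx\sum_{T\in\T}W_T^2\,e(T)^2
\end{equation}
uniformly for all weights $W$ that vary slowly with the position and the size of $T$. The constant weight corresponds to \eqref{eq:known}. Other weights show that the indicators are large essentially where $u$ is badly approximated, and conversely.

This information replaces estimator reduction, discrete reliability, and quasi-orthogonality for the HHO method. Theorem~\ref{thm:instance} shows that the meshes $\T_\ell$ of the standard adaptive loop satisfy
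\[
\err(\T_\ell)\le C\min\big\{\err(\T):\ C(\#\T-\#\T_0)\le\#\T_\ell-\#\T_0\big\}
\]
for any $k\ge0$, $n\ge2$, and $0<\theta<1$. The minimum runs over all regular bisection refinements of $\T_0$, and $C$ is independent of $f$ and $\ell$. The theorem covers all three adaptive algorithms tested in \cite{BCGT}.

\subsection{Further contributions and outline}
Section~\ref{sec:found} prepares a fixed multilevel frame of $H^1_0(\Omega)$. Almost diagonal matrices are a standard tool of adaptive wavelet methods \cite{CDD}, and the weighted bound for their inverse follows the idea of Combes and Thomas \cite{CoT}; cf.\ also Jaffard \cite{Ja}. Section~\ref{sec:weighted} shows that the HHO interpolation maps this frame onto a frame of the HHO space with an almost diagonal Gram matrix and deduces \eqref{eq:intro}. Remark~\ref{rem:means} answers the question on $p$-robustness in \cite[Remark 2]{BCGT}. Section~\ref{sec:afem} analyses the adaptive algorithm. Its final counting argument also upgrades the rate optimality of \cite{DS} for conforming elements to instance optimality.

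\subsection{Overall notation}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded polyhedral Lipschitz domain. Set $V:=H^1_0(\Omega)$, $a(v,w):=(\nabla v,\nabla w)$, and $\trb{v}:=\|\nabla v\|$. The symbols $(\bullet,\bullet)_G$ and $\|\bullet\|_G$ refer to $L^2(G)$, with $G=\Omega$ if omitted, and the index pw indicates piecewise derivatives.

The mesh $\T$ is a regular (conforming) and shape-regular triangulation into closed simplices $T$ with diameter $h_T$, barycentre $x_T$, facets $\F(T)$, and outer normal $\nu_T$. The simplices that intersect $T$ form the set $\T(T)$ with union $\omega(T)$. The jump $[v]_F$ of a scalar function equals its trace on boundary facets. The $L^2$ projections onto $P_k(\T)$ and $P_k(F)$ are $\Pi_k$ and $\Pi_{F,k}$, and $S^m_0(\T):=P_m(\T)\cap V$. Abbreviate $\osc(T):=h_T\|(1-\Pi_k)f\|_T$ and
\[
\app_T(v):=\min_{p\in P_{k+1}(T)}\|\nabla(v-p)\|_T\le\dev_T(v):=\min_{\xi\in\R^n}\|\nabla v-\xi\|_{\omega(T)} .
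\]
Any quantity $\mu(T)$ extends to sets of simplices by $\mu(\M)^2:=\sum_{T\in\M}\mu(T)^2$.

The constants in $\lesssim$ and $\approx$ depend only on $\Omega$, $k$, and the shape-regularity, unless stated otherwise. The continuous piecewise affine function with nodal values $\max_{T\ni z}h_T$ is equivalent to the mesh-size $h_\T$ and has a bounded gradient. Since $\Omega$ is a Lipschitz domain, this implies
\begin{equation}\label{eq:grading}
h_T\lesssim h_K+\dist(T,K)\qquad\text{for all }T,K\in\T .
\end{equation}

\section{Foundations of the weighted error analysis}\label{sec:found}
This section is independent of the HHO method. Fix a triangulation $\mathcal K_0$ of $\Omega$ and its nested, uniformly shape-regular, uniform refinements $\mathcal K_j$ of mesh-size $\approx2^{-j}$. They are unrelated to $\T$. Let $\Lambda$ be the set of pairs $\lambda=(j,z)$ with an interior vertex $z$ of $\mathcal K_j$, and set $h_\lambda:=2^{-j}$ and $x_\lambda:=z$. The associated nodal basis function $\varphi_\lambda\in S^1_0(\mathcal K_j)$ has the support $\omega_\lambda$ and is scaled to $\trb{\varphi_\lambda}=1$. Hence
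\begin{equation}\label{eq:scale}
\|\varphi_\lambda\|_{L^\infty(\Omega)}\lesssim h_\lambda^{1-n/2}\quad\text{and}\quad\|\nabla\varphi_\lambda\|_{L^\infty(\Omega)}\lesssim h_\lambda^{-n/2}.
\end{equation}
The classical multilevel norm equivalence \cite{BY,Os} states that $\sum_\lambda c_\lambda\varphi_\lambda$ converges in $V$ for all $c\in\ell^2(\Lambda)$ and that
\begin{equation}\label{eq:bpx}
\trb{v}\approx\min\Big\{\nl{c}:\ v=\sum_{\lambda\in\Lambda}c_\lambda\varphi_\lambda\Big\}\qquad\text{for all }v\in V .
\end{equation}
Duality and piecewise Poincar\'e inequalities show, for $v\in V$ and $\phi\in L^2(\Omega)$ with $\Pi_0\phi=0$,
\begin{equation}\label{eq:bessel}
\sum_{\lambda\in\Lambda}a(v,\varphi_\lambda)^2\approx\trb{v}^2\quad\text{and}\quad\sum_{\lambda\in\Lambda}(\phi,\varphi_\lambda)^2\lesssim\|h_\T\phi\|^2 .
\end{equation}

Let each of $\alpha,\beta,\gamma$ be a simplex or an index in $\Lambda$, and define
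\[
D(\alpha,\beta):=\frac{|x_\alpha-x_\beta|+\max\{h_\alpha,h_\beta\}}{\min\{h_\alpha,h_\beta\}}\ge1=D(\alpha,\alpha).
\]
This symmetric function satisfies $D(\alpha,\gamma)\le D(\alpha,\beta)D(\beta,\gamma)$. Indeed, if $h_\alpha\le h_\gamma$, then
\[
D(\alpha,\beta)D(\beta,\gamma)\ge\frac{|x_\alpha-x_\beta|}{h_\alpha}+\frac{h_\beta}{h_\alpha}\,\frac{|x_\beta-x_\gamma|+h_\gamma}{h_\beta}\ge D(\alpha,\gamma).
\]
A \emph{$\sigma$-weight} is a family of positive numbers with $W_\alpha\le D(\alpha,\beta)^\sigma W_\beta$ for all $\alpha,\beta$. It acts on sequences by multiplication. For $\sigma\le1$, its values on neighbouring simplices are comparable.

A matrix $B$ is \emph{almost diagonal} if the matrix with entries $|B_{\alpha\beta}|D(\alpha,\beta)^{1/4}$ has an $\ell^2$ operator norm $\lesssim1$. Sums, transposes, and (by the submultiplicativity of $D$) products preserve this property. It implies
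\begin{equation}\label{eq:WB}
\nl{WBx}\lesssim\nl{Wx}\qquad\text{for all $\sigma$-weights $W$ with }\sigma\le1/4 .
\end{equation}

Say that $\lambda$ \emph{meets} $T$ if $\omega_\lambda\cap T\ne\emptyset$. Given a small $\delta>0$, call $\lambda$ \emph{fine} if it meets some $T\in\T$ with $h_\lambda<\delta h_T$. The remaining \emph{coarse} indices form a finite set $\Lc$. If such a fine $\lambda$ also meets $K\in\T$, then \eqref{eq:grading} shows $h_T\lesssim h_K+\delta h_T$ and $h_K\lesssim h_T$. Thus, for sufficiently small $\delta$ and with constants independent of $\delta$,
\begin{equation}\label{eq:fine}
\text{each fine $\lambda$ meets $\lesssim1$ simplices $K\in\T$, and all of them satisfy }h_\lambda\lesssim\delta h_K .
\end{equation}
Lemma~\ref{lem:frame} below fixes $\delta$ in terms of $\Omega$, $k$, and the shape-regularity. Elsewhere, constants may depend on $\delta$.

\begin{lemma}[almost diagonal matrices]\label{lem:diag}
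The matrices $A:=(a(\varphi_\lambda,\varphi_\mu))_{\lambda,\mu\in\Lambda}$ and $E:=(\dev_T(\varphi_\lambda))_{T\in\T,\lambda\in\Lc}$ are almost diagonal.
\end{lemma}
\begin{proof}
For $\lambda=(j,z)$, let $\Gamma_\lambda$ be the union of the boundaries of the simplices of $\mathcal K_j$ in $\omega_\lambda$. By the symmetry of $A$, it suffices to consider the entries that couple $\lambda$ with $\beta=\mu$ for $h_\mu\le h_\lambda$, or with $\beta=T$ for $\lambda\in\Lc$. If the connected set $\omega_\mu$ resp.\ $\omega(T)$ does not intersect $\Gamma_\lambda$, then $\nabla\varphi_\lambda$ is constant on it and the entry vanishes (recall $\int_\Omega\nabla\varphi_\mu\,dx=0$). Otherwise,
\[
h_\beta\lesssim h_\lambda,\qquad\dist(x_\beta,\Gamma_\lambda)\lesssim h_\beta,\qquad D(\lambda,\beta)\lesssim h_\lambda/h_\beta ,
\]
and \eqref{eq:scale} bounds the entry by a multiple of $(h_\beta/h_\lambda)^{n/2}$.

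Consider the block with $h_\lambda=2^{-j}$ and $2^{-j-m-1}<h_\beta\le2^{-j-m}$, where the integer $m$ is bounded from below. Since $\Gamma_\lambda$ consists of $\lesssim1$ facets, each $\lambda$ is coupled with $\lesssim2^{m(n-1)}$ objects $\beta$. Each $\beta$ is coupled with $\lesssim1$ indices $\lambda$. The Schur test bounds the norm of this block, including the factors $D^{1/4}$, by a multiple of
\[
2^{m(n-1)/2}\,2^{-mn/2}\,2^{m/4}=2^{-m/4}.
\]
For fixed $m$, the blocks for different $j$ occupy disjoint rows and columns. The sum over $m$ concludes the proof.
\end{proof}

\begin{lemma}[weighted expansion]\label{lem:CT}
Let $(\psi_\lambda)_{\lambda\in\Lambda'}$, $\Lambda'\subset\Lambda$, be a family in a Hilbert space $X\neq\{0\}$ with Gram matrix $G$. Suppose $\kappa\|x\|_X^2\le\sum_\lambda(x,\psi_\lambda)_X^2$ for all $x\in X$ and some $\kappa>0$, and suppose that $(|G_{\lambda\mu}|D(\lambda,\mu)^{1/4})$ has norm at most $M$. Then any $x\in X$ has an expansion $x=\sum_\lambda c_\lambda\psi_\lambda$ such that $b_\lambda:=(x,\psi_\lambda)_X$ satisfies
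\[
\nl{Wc}\le4M\kappa^{-2}\nl{Wb}\qquad\text{for all $\sigma$-weights $W$ with }\sigma\le\kappa/(16M).
\]
\end{lemma}
\begin{proof}
The operator $\Psi c:=\sum_\lambda c_\lambda\psi_\lambda$ satisfies $G=\Psi^*\Psi$ and $\kappa\le\Psi\Psi^*\le M$. Hence the spectrum of $G$ lies in $\{0\}\cup[\kappa,M]$. The circle $\mathcal C$ with diameter $[\kappa/2,M+\kappa/2]$ has distance at least $\kappa/2$ from this set. The pseudo-inverse of $G$ reads
\[
G^+=\frac1{2\pi i}\oint_{\mathcal C}z^{-1}(z-G)^{-1}\,dz ,
\]
and $c:=G^+b=\Psi^*(\Psi\Psi^*)^{-1}x$ satisfies $\Psi c=x$.

Suppose first that $W$ and $W^{-1}$ are bounded. Since $4\sigma\le1$, concavity shows
\[
|W_\lambda/W_\mu-1|\le D(\lambda,\mu)^\sigma-1\le4\sigma D(\lambda,\mu)^{1/4}.
\]
Thus $\|WGW^{-1}-G\|\le4\sigma M\le\kappa/4$. A Neumann series provides
\[
\|W(z-G)^{-1}W^{-1}\|=\|(z-WGW^{-1})^{-1}\|\le4/\kappa\qquad\text{for }z\in\mathcal C,
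\]
whence $\|WG^+W^{-1}\|\le4M\kappa^{-2}$. For general $W$, apply this to the $\sigma$-weights $\min\{N,\max\{W,1/N\}\}$ and let $N\to\infty$.
\end{proof}

\section{Weighted a posteriori HHO error control}\label{sec:weighted}
\subsection{Hybrid high-order methodology}
The space $V_h$ consists of all $v_h=(v_\T,v_\F)$ with $v_\T\in P_k(\T)$ and $v_\F|_F\in P_k(F)$ on each facet, where $v_\F=0$ on $\partial\Omega$. The interpolation $\mathrm I:V\to V_h$ reads $\mathrm Iv:=(\Pi_kv,(\Pi_{F,k}v)_F)$. The reconstruction $Rv_h\in P_{k+1}(\T)$ is determined by $\Pi_0Rv_h=\Pi_0v_\T$ and
\begin{equation}\label{eq:R}
(\nabla Rv_h,\nabla p)_T=-(v_\T,\Delta p)_T+(v_\F,\nabla p\cdot\nu_T)_{\partial T}\qquad\text{for all }p\in P_{k+1}(T).
\end{equation}
With $S_{TF}v_h:=\Pi_{F,k}(v_\T+(1-\Pi_k)Rv_h)|_T-v_\F|_F$, define
\begin{align*}
s_T(v_h,w_h)&:=\sum_{F\in\F(T)}h_F^{-1}(S_{TF}v_h,S_{TF}w_h)_F,\\
a_T(v_h,w_h)&:=(\nabla Rv_h,\nabla Rw_h)_T+s_T(v_h,w_h).
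\end{align*}
The scalar product $a_h:=\sum_{T\in\T}a_T$ induces the norm $\|\bullet\|_h$. The discrete solution $u_h=(u_\T,u_\F)\in V_h$ solves
\begin{equation}\label{eq:hho}
a_h(u_h,v_h)=(f,v_\T)\qquad\text{for all }v_h\in V_h ,
\end{equation}
and $\stab(T):=s_T(u_h,u_h)^{1/2}$. The operators $\mathrm I$, $R$ and the forms $s_T$, $a_T$ also act locally on a single simplex. The analysis uses three known properties.
\begin{itemize}
\item[(H1)] For $v\in H^1(T)$, $\nabla R\mathrm Iv$ is the $L^2(T)$ projection of $\nabla v$ onto $\nabla P_{k+1}(T)$. Any $p\in P_{k+1}(T)$ satisfies $R\mathrm Ip=p$ and $s_T(\mathrm Ip,\bullet)=0$.
\item[(H2)] $a_T(v_h,v_h)\approx\|\nabla v_\T\|_T^2+h_T^{-1}\|v_\T-v_\F\|_{\partial T}^2$.
\item[(H3)] Any $v_h\in V_h$ equals $\mathrm Iv$ for some $v\in V$ with $\trb v\lesssim\|v_h\|_h$.
\end{itemize}
For (H1)--(H2) see \cite[Chapter 2]{DD}. Property (H3) follows from nodal averaging and a correction of the facet and volume moments by bubble functions; see \cite[Subsection 4.3]{EZ} and the proof of \cite[Theorem 5]{BCGT}. Any fixed positive multiple of $s_T$ has the same properties.

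Property (H2) and inverse estimates show the first bound in
\begin{equation}\label{eq:Istab}
a_T(\mathrm Iv,\mathrm Iv)\lesssim h_T^{-2}\|v\|_T^2+h_T^{-1}\|v\|_{\partial T}^2,\qquad a_T(\mathrm Iv,\mathrm Iv)\lesssim\|\nabla v\|_T^2 ,
\end{equation}
and the second follows after subtraction of the mean. By (H1), the consistency defect $d_T(v,w):=a_T(\mathrm Iv,\mathrm Iw)-(\nabla v,\nabla w)_T$ vanishes if $v$ or $w$ belongs to $P_{k+1}(T)$. Consequently,
\begin{equation}\label{eq:defect}
|d_T(v,w)|\lesssim\app_T(v)\app_T(w)\quad\text{and}\quad s_T(\mathrm Iv,\mathrm Iv)\lesssim\app_T(v)^2 .
\end{equation}

\subsection{Weighted reliability and efficiency}
The lowest-order scheme sees only $\Pi_0f$ and so requires an additional data term. Define $g\in\ell^2(\Lambda)$ by
\[
g_\lambda:=((1-\Pi_0)f,\varphi_\lambda)\ \text{ if }k=0\qquad\text{and}\qquad g:=0\ \text{ if }k\ge1 .
\]
Then $\nl g\lesssim\osc(\T)$ by \eqref{eq:bessel}. Regard $\eta$, $e$, and $\stab$ as sequences indexed by $\T$.

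\begin{theorem}[weighted error control for HHO]\label{thm:weighted}
There exists $\sigma>0$, depending only on $\Omega$, $k$, and the shape-regularity of $\T$, with the following properties.
\begin{itemize}
\item[(a)] If $k\ge1$ or $f\in P_0(\T)$, then every $\sigma$-weight $W$ on $\T$ satisfies
\[
\nl{W\stab}\lesssim\nl{We}\approx\nl{W\eta}.
\]
\item[(b)] For all $k\ge0$ and $f\in L^2(\Omega)$, every $2\sigma$-weight $W$ on $\T\cup\Lambda$ satisfies
\[
\nl{W\eta}+\nl{W\stab}\lesssim\nl{We}+\|Wg\|_{\ell^2(\Lc)} .
\]
\item[(c)] For all $k\ge0$ and $f\in L^2(\Omega)$, it holds that $\err(\T)\approx\eta(\T)\approx e(\T)$.
\end{itemize}
\end{theorem}

\begin{example}[weights]
The powers $W_T=h_T^t$ with $|t|\le\sigma$ are $\sigma$-weights, and so is $W_T=D(T,K)^{-\sigma}$ for fixed $K\in\T$. The latter choice in (a) gives
\[
\eta(K)^2\lesssim\sum_{T\in\T}D(T,K)^{-2\sigma}e(T)^2\quad\text{and}\quad e(K)^2\lesssim\sum_{T\in\T}D(T,K)^{-2\sigma}\eta(T)^2 .
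\]
\end{example}

\subsection{Proof of Theorem~\ref{thm:weighted}}
The first lemma makes Lemma~\ref{lem:CT} available in the HHO space.

\begin{lemma}[discrete frame]\label{lem:frame}
For a sufficiently small $\delta\approx1$, any $v_h\in V_h$ satisfies
\[
\|v_h\|_h^2\lesssim\sum_{\lambda\in\Lc}a_h(v_h,\mathrm I\varphi_\lambda)^2 ,
\]
and the Gram matrix $(a_h(\mathrm I\varphi_\lambda,\mathrm I\varphi_\mu))_{\lambda,\mu\in\Lc}$ is almost diagonal.
\end{lemma}
\begin{proof}
The constants in the proof of the first claim are independent of $\delta$. Property (H3) and \eqref{eq:bpx} provide $v_h=\mathrm I\sum_\lambda c_\lambda\varphi_\lambda$ with $\nl c\lesssim\|v_h\|_h$. The fine part $t:=\sum_{\lambda\notin\Lc}c_\lambda\varphi_\lambda$ satisfies $\trb t\lesssim\nl c$. By \eqref{eq:fine}, only levels with $2^{-j}\lesssim\delta h_T$ contribute to $t$ on $T\in\T$. The supports on one level have finite overlap and $\|\varphi_\lambda\|\lesssim h_\lambda$. A Cauchy inequality over the levels therefore shows
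\[
\|t\|_T^2\lesssim\delta^2h_T^2\sum_{\lambda\notin\Lc\text{ meets }T}c_\lambda^2 .
\]
This and \eqref{eq:fine} imply $\|h_\T^{-1}t\|\lesssim\delta\nl c$. The multiplicative trace inequality and \eqref{eq:Istab} lead to $\|\mathrm It\|_h^2\lesssim\|h_\T^{-1}t\|^2+\|h_\T^{-1}t\|\,\trb t\lesssim\delta\|v_h\|_h^2$. Hence
\begin{align*}
\|v_h\|_h^2&=\sum_{\lambda\in\Lc}c_\lambda a_h(v_h,\mathrm I\varphi_\lambda)+a_h(v_h,\mathrm It)\\
&\lesssim\|v_h\|_h\Big(\sum_{\lambda\in\Lc}a_h(v_h,\mathrm I\varphi_\lambda)^2\Big)^{1/2}+\delta^{1/2}\|v_h\|_h^2 .
\end{align*}
A small $\delta$ absorbs the last term and is fixed from now on. Finally, \eqref{eq:defect} shows $|a_h(\mathrm I\varphi_\lambda,\mathrm I\varphi_\mu)|\lesssim|A_{\lambda\mu}|+(E^\top E)_{\lambda\mu}$, and Lemma~\ref{lem:diag} proves the second claim.
\end{proof}

The homogeneous part of the indicators and the stabilization define the seminorm
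\[
|v_h|_T^2:=h_T^2\|\Delta Rv_h\|_T^2+h_T\sum_{F\in\F(T)}\|[\nabla_\pw Rv_h]_F\|_F^2+s_T(v_h,v_h).
\]

\begin{lemma}[local bounds]\label{lem:local}
Any $T\in\T$ and $v\in V$ satisfy
\[
|\mathrm Iv|_T\lesssim\dev_T(v)\quad\text{and}\quad\eta(T)+\stab(T)\lesssim e(\T(T))+|u_h-\mathrm Iu|_T .
\]
\end{lemma}
\begin{proof}
Set $q:=R\mathrm Iv$, so that $\|\nabla(v-q)\|_K=\app_K(v)$ for all $K\in\T$. Since $[v]_F=0$ on every facet $F$, inverse, trace, and Poincar\'e inequalities bound the tangential gradient of the jump by
\begin{equation}\label{eq:tang}
h_F^{1/2}\|\nabla_F[q]_F\|_F\lesssim h_F^{-1/2}\|(1-\Pi_{F,0})[q-v]_F\|_F\lesssim\sum_{K\in\T,\,K\supset F}\app_K(v).
\end{equation}
For any $\xi\in\R^n$, inverse estimates bound the Laplacian and the interior jumps in $|\mathrm Iv|_T$ by $\|\nabla_\pw q-\xi\|_{\omega(T)}$. This is at most $\|\nabla v-\xi\|_{\omega(T)}$ by (H1). Together with \eqref{eq:tang} on boundary facets and \eqref{eq:defect}, this proves the first claim.

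Now let $v=u$. The bubble-function estimates \cite[Subsection 1.4.5]{Vf} apply to every $q\in P_{k+1}(\T)$. They bound $h_T\|f+\Delta q\|_T$ and the weighted normal jumps of $\nabla_\pw q$ by $\|\nabla_\pw(u-q)\|_{\omega(T)}+\osc(\T(T))\lesssim e(\T(T))$. The same bound holds for the tangential jumps by \eqref{eq:tang} and for $s_T(\mathrm Iu,\mathrm Iu)^{1/2}$ by \eqref{eq:defect}. A triangle inequality concludes the proof.
\end{proof}

The reliability rests on a conforming companion that is controlled without the stabilization. It plays the role of the Helmholtz decomposition in \cite{BCGT}.

\begin{lemma}[conforming companion]\label{lem:comp}
There exists $v\in S^{k+n}_0(\T)$ with $\Pi_0\nabla v=\Pi_0\nabla_\pw Ru_h$ and $\|\nabla(v-Ru_h)\|_T\lesssim\eta(\T(T))$ for all $T\in\T$.
\end{lemma}
\begin{proof}
An integration by parts in \eqref{eq:R} shows
\begin{equation}\label{eq:ibp}
(u_\F-Ru_h,\nabla p\cdot\nu_T)_{\partial T}=(u_\T-Ru_h,\Delta p)_T\qquad\text{for all }p\in P_{k+1}(T).
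\end{equation}
Let $m_{TF}$ be the mean of $u_\F-Ru_h|_T$ over $F\in\F(T)$. Affine $p$ in \eqref{eq:ibp} give $\sum_Fm_{TF}|F|\,\nu_T|_F=0$. Up to a factor, the only linear relation among the $n+1$ vectors $|F|\,\nu_T|_F$ is that their sum vanishes. Hence $m_{TF}=:m_T$ is independent of $F$.

The function $\tilde u|_T:=Ru_h|_T+m_T$ thus has the same facet means as $u_\F$, and all its jumps have mean zero. A Poincar\'e inequality on $F$ shows $\|[\tilde u]_F\|_F\lesssim h_F\|[\nabla_\pw Ru_h]_F\|_F$. The nodal average $\mathcal A\tilde u\in S^{k+1}_0(\T)$ therefore satisfies \cite{KP}
\begin{equation}\label{eq:avg}
h_T^{-2}\|\tilde u-\mathcal A\tilde u\|_T^2\lesssim\sum_{F\cap T\ne\emptyset}h_F^{-1}\|[\tilde u]_F\|_F^2\lesssim\eta(\T(T))^2 .
\end{equation}
Add to $\mathcal A\tilde u$ one multiple of the facet bubble for each interior facet, so that the result $v$ has the same facet means as $\tilde u$. Inverse estimates and \eqref{eq:avg} provide the asserted bound. The Gauss theorem shows $\int_T\nabla(v-\tilde u)\,dx=0$.
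\end{proof}

\begin{remark}[means of the jumps]\label{rem:means}
If $k\ge1$, then $p=|x-x_T|^2/2$ is admissible in \eqref{eq:ibp} and yields $n|T|m_T=0$. Hence $\Pi_{F,0}[Ru_h]_F=0$ on all facets.

For any $k$, the local vector $z_h:=u_h-\mathrm IRu_h$ satisfies $a_T(z_h,z_h)=\stab(T)^2$. Its volume mean is zero and its facet means equal $m_T$, so (H2) implies $h_T^{n-2}m_T^2\lesssim\stab(T)^2$. This and Theorem~\ref{thm:weighted}(b) with $W\equiv1$ cover the single remaining degree $k=0$. Consequently, $\sum_Fh_F^{-1}\|\Pi_{F,0}[Ru_h]_F\|_F^2\le C\err(\T)^2$ holds with $C$ independent of $k$, as asked in \cite[Remark 2]{BCGT}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Lemma~\ref{lem:CT} applies to $(\varphi_\lambda)_{\lambda\in\Lambda}$ in $(V,a)$ by \eqref{eq:bessel} and Lemma~\ref{lem:diag}. It applies to $(\mathrm I\varphi_\lambda)_{\lambda\in\Lc}$ in $(V_h,a_h)$ by Lemma~\ref{lem:frame}. Choose $0<\sigma\le1/8$ so small that it covers all $2\sigma$-weights in both cases.

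\medskip\emph{Step 1} proves (b). For $w_h:=u_h-\mathrm Iu$ and $\lambda\in\Lc$, \eqref{eq:hho} and $a(u,\varphi_\lambda)=(f,\varphi_\lambda)$ show
\[
b_\lambda:=a_h(w_h,\mathrm I\varphi_\lambda)=-((1-\Pi_k)f,\varphi_\lambda)-\sum_{T\in\T}d_T(u,\varphi_\lambda).
\]
If $k\ge1$, then $(1-\Pi_k)f$ is orthogonal to $P_1(\T)$, and a Poincar\'e inequality gives $|((1-\Pi_k)f,\varphi_\lambda)_T|\lesssim\osc(T)E_{T\lambda}$. This and \eqref{eq:defect} imply $|b_\lambda|\lesssim(E^\top e)_\lambda+|g_\lambda|$ for all $k\ge0$. Lemma~\ref{lem:CT} and \eqref{eq:WB} provide
\[
w_h=\sum_{\lambda\in\Lc}c_\lambda\,\mathrm I\varphi_\lambda\quad\text{with}\quad\nl{Wc}\lesssim\nl{We}+\|Wg\|_{\ell^2(\Lc)} .
\]
Lemma~\ref{lem:local} shows
\[
\eta(T)+\stab(T)\lesssim e(\T(T))+\sum_{\lambda\in\Lc}E_{T\lambda}|c_\lambda| .
\]
Another application of \eqref{eq:WB} concludes the proof of (b).

\medskip\emph{Step 2} proves (c). Let $w:=u-v$ with $v$ from Lemma~\ref{lem:comp}. Set $r:=f+\Delta_\pw v$, let $J$ be the normal jump of $\nabla v$ on interior facets, and set $J:=0$ on $\partial\Omega$. An integration by parts shows
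\begin{equation}\label{eq:res}
a(w,\varphi)=(r,\varphi)-\sum_F(J,\varphi)_F\qquad\text{for all }\varphi\in V .
\end{equation}
Define
\[
\zeta(T):=\eta(T)+\|\nabla(v-Ru_h)\|_T+h_T\|r\|_T+h_T^{1/2}\|J\|_{\partial T}.
\]
Lemma~\ref{lem:comp} and inverse estimates bound $\zeta(T)$ by the indicators $\eta$ on two layers of simplices around $T$. Hence $\nl{W\zeta}\lesssim\nl{W\eta}$ for every $\sigma$-weight. Note also that $\osc(T)\le\eta(T)$.

For $\varphi_1\in S^1_0(\T)$, Lemma~\ref{lem:comp}, (H1), and \eqref{eq:hho} show $a(v,\varphi_1)=a_h(u_h,\mathrm I\varphi_1)=(\Pi_kf,\varphi_1)$. Let $\varphi_1$ be the Scott--Zhang interpolation \cite{SZ} of $\varphi\in V$. This operator is local, stable, and reproduces affine functions, so
\[
h_T^{-1}\|\varphi-\varphi_1\|_T+h_T^{-1/2}\|\varphi-\varphi_1\|_{\partial T}\lesssim\dev_T(\varphi).
\]
The identity \eqref{eq:res} for $\varphi-\varphi_1$ thus leads to
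\begin{equation}\label{eq:res2}
|a(w,\varphi)|\lesssim\sum_{T\in\T}\zeta(T)\dev_T(\varphi)+|((1-\Pi_k)f,\varphi_1)| .
\end{equation}
The last term is $\lesssim\osc(\T)\trb\varphi$. The choice $\varphi=w$ gives $\trb w\lesssim\eta(\T)$ and so $\err(\T)\lesssim\eta(\T)$. Part (b) with $W\equiv1$ gives $\eta(\T)\lesssim e(\T)$, and $e(\T)\le\err(\T)$ holds by definition.

\medskip\emph{Step 3} extends a $\sigma$-weight $W$ from $\T$ to $\T\cup\Lambda$. The formula
\[
W_\alpha:=\min_{K\in\T}D(\alpha,K)^{2\sigma}W_K
\]
reproduces the given values on $\T$ and defines a $2\sigma$-weight. Suppose that a fine $\lambda$ meets $T\in\T$. Then $D(T,\lambda)\lesssim h_T/h_\lambda$ by \eqref{eq:fine}. For any $K\in\T$, \eqref{eq:grading} shows
\[
h_T\lesssim h_K+|x_K-x_\lambda|+h_\lambda\le2h_\lambda D(\lambda,K).
\]
Hence $D(T,K)\le D(T,\lambda)D(\lambda,K)\lesssim D(\lambda,K)^2$ and $W_T\lesssim D(\lambda,K)^{2\sigma}W_K$. The minimum over $K$ proves the first bound in
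\begin{equation}\label{eq:ext}
W_T\lesssim W_\lambda\lesssim(h_T/h_\lambda)^{1/4}W_T ,
\end{equation}
and the second follows from $2\sigma\le1/4$.

\medskip\emph{Step 4} proves (a). Under its hypothesis, $g$ and the last term in \eqref{eq:res2} vanish. Steps 1 and 3 provide the upper bounds by $\nl{We}$, and it remains to show $\nl{We}\lesssim\nl{W\eta}$.

Set $b_\lambda:=a(w,\varphi_\lambda)$. For coarse $\lambda$, \eqref{eq:res2} reads $|b_\lambda|\lesssim(E^\top\zeta)_\lambda$. For fine $\lambda$, \eqref{eq:scale}, \eqref{eq:fine}, and \eqref{eq:res} give
\[
b_\lambda^2\lesssim\sum_{T:\ \lambda\text{ meets }T}\big(h_\lambda^2\|r\|_{T\cap\omega_\lambda}^2+h_\lambda\|J\|_{\partial T\cap\omega_\lambda}^2\big).
\]
The finite overlap on each level and \eqref{eq:ext} imply
\[
\sum_{\lambda\notin\Lc}W_\lambda^2b_\lambda^2\lesssim\sum_{T\in\T}W_T^2\zeta(T)^2\sum_{j:\,2^{-j}\lesssim h_T}(2^{-j}/h_T)^{1/2}\lesssim\nl{W\zeta}^2 .
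\]
This, \eqref{eq:WB}, and Lemma~\ref{lem:CT} provide $w=\sum_{\lambda\in\Lambda}c_\lambda\varphi_\lambda$ with $\nl{Wc}\lesssim\nl{W\zeta}$. Since $u=v+w$ and $\app_T(v)\le\|\nabla(v-Ru_h)\|_T$, a triangle inequality and \eqref{eq:bpx} for the fine part show
\[
e(T)\lesssim\zeta(T)+\sum_{\lambda\in\Lc}E_{T\lambda}|c_\lambda|+\Big(\sum_{\lambda\notin\Lc\text{ meets }T}c_\lambda^2\Big)^{1/2}.
\]
Multiply by $W_T$, square, and sum over $T\in\T$. Then \eqref{eq:WB}, \eqref{eq:ext}, and \eqref{eq:fine} result in $\nl{We}\lesssim\nl{W\zeta}+\nl{Wc}\lesssim\nl{W\eta}$.
\end{proof}

\section{Instance optimality of the adaptive algorithm}\label{sec:afem}
\subsection{Adaptive algorithm and main result}
Let the initial triangulation $\T_0$ satisfy the matching condition of \cite{St} for newest-vertex bisection. Let $\mathbb F$ consist of the simplices of $\T_0$ and all their descendants. A \emph{partition} $\cP\subset\mathbb F$ results from $\T_0$ by finitely many bisections and may have hanging nodes. The number of bisected simplices equals $\#\cP-\#\T_0$. The regular partitions form the set $\mathbb T$.

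The indicators $\rho(T)\ge0$ that drive the algorithm may be any quantities with
\begin{equation}\label{eq:rho}
\eta(\T)\lesssim\rho(\T)\quad\text{and}\quad\rho(T)\lesssim\eta(\T(T))+\stab(\T(T))\qquad\text{for all }T\in\T\in\mathbb T .
\end{equation}

\medskip\noindent\textbf{Adaptive algorithm.} Given $0<\theta<1$ and $C_{\rm mark}\ge1$, repeat for $\ell=0,1,2,\dots$:
\begin{enumerate}
\item Solve \eqref{eq:hho} on $\T_\ell$ and compute the indicators $\rho_\ell(T)$ for $T\in\T_\ell$.
\item Mark a set $\M_\ell\subset\T_\ell$ with $\theta\rho_\ell(\T_\ell)^2\le\rho_\ell(\M_\ell)^2$ whose cardinality is minimal up to the factor $C_{\rm mark}$.
\item Let $\T_{\ell+1}\in\mathbb T$ be the coarsest refinement of $\T_\ell$ in which all of $\M_\ell$ is bisected.
\end{enumerate}

\begin{example}[indicators]
The choice $\rho=\eta$ satisfies \eqref{eq:rho}, also with $|T|^{1/n}$ in place of $h_T$. So do the indicators $\eta_{\rm HHO}(T)$ and $\eta_{{\rm eq},0}(T)$ of \cite[Subsection 5.5]{BCGT}. Both estimators control $\err(\T)$ by \cite[Theorem 4.3]{DD} and \cite[Theorem 3]{BCGT}, which gives the first bound in \eqref{eq:rho}. The second bound holds term by term. The volume terms are $\lesssim\eta(T)$ and the boundary residual in $\eta_{\rm HHO}(T)$ is $\lesssim\stab(T)$. The equilibrated flux is controlled by the residuals on $\T(T)$ in Step 3.1 of the proof of \cite[Theorem 3]{BCGT}. The term $\|\nabla(1-\mathcal A)Ru_h\|_T$ is controlled as in \eqref{eq:avg} with the bound on $m_T$ from Remark~\ref{rem:means}.
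\end{example}

\begin{theorem}[instance optimality]\label{thm:instance}
Let $n\ge2$, $k\ge0$, and $0<\theta<1$. There exist $C\ge1$ and $0<q<1$, depending only on $\T_0$, $k$, $\theta$, $C_{\rm mark}$, and the constants in \eqref{eq:rho}, such that the following holds for all $f\in L^2(\Omega)$ and $\ell,m\in\mathbb N_0$.
\begin{itemize}
\item[(a)] $\err(\T_{\ell+m})\le Cq^m\err(\T_\ell)$.
\item[(b)] Every partition $\cP$ with $C(\#\cP-\#\T_0)\le\#\T_\ell-\#\T_0$ satisfies $\err(\T_\ell)\le C\,e(\cP)$.
\end{itemize}
\end{theorem}

Since $e(\T)\le\err(\T)$ for $\T\in\mathbb T$, part (b) implies instance optimality in the sense of \cite{DKS}. The choice $N=\lfloor(\#\T_\ell-\#\T_0)/C\rfloor$ below shows optimal rates: for every $s>0$,
\[
\sup_{\ell}\,(1+\#\T_\ell-\#\T_0)^s\err(\T_\ell)\le C(2C)^s\sup_{N\in\mathbb N_0}\,(1+N)^s\min_{\T\in\mathbb T,\ \#\T-\#\T_0\le N}\err(\T).
\]

\subsection{Proof of Theorem~\ref{thm:instance}}
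Constants may now depend on the quantities listed in the theorem. The proof uses three known properties of newest-vertex bisection.
\begin{itemize}
\item[(B1)] The simplices in $\mathbb F$ are uniformly shape-regular, and those of generation $m$ have diameter $\approx2^{-m/n}$ \cite{St}.
\item[(B2)] $\#\T_\ell-\#\T_0\lesssim\sum_{j<\ell}\#\M_j$ \cite{BDD,St}.
\item[(B3)] One refinement step raises the generation of any simplex by at most a fixed number $d_0\in\mathbb N$ \cite{GSS}.
\end{itemize}
Simplices of one generation do not overlap. Hence (B1) provides, for each $L\ge1$, a constant $C_L$ with
\begin{equation}\label{eq:count}
\#\{T\in\mathbb F:\ D(\alpha,T)\le L\}\le C_L\qquad\text{for all }\alpha\in\mathbb F\cup\Lambda .
\end{equation}
The definition \eqref{eq:e} shows, for non-overlapping simplices $K_i\subset T$,
\begin{equation}\label{eq:super}
\sum_ie(K_i)^2\le e(T)^2 .
\end{equation}
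In particular, $e$ decreases under refinement, and so does $\osc$. Theorem~\ref{thm:weighted} and \eqref{eq:rho} imply $\rho(\T)\approx e(\T)\approx\err(\T)$.

For a set $\cS$ of simplices, let $D(\alpha,\cS):=\min_{T\in\cS}D(\alpha,T)$ and
\[
B_L(\cS):=\{\alpha\in\mathbb F\cup\Lambda:\ D(\alpha,\cS)\le L\},\qquad B_L(\emptyset):=\emptyset .
\]

\begin{lemma}[localization]\label{lem:loc}
Any $\cS\subset\T\in\mathbb T$ and $L\ge1$ satisfy, with a constant independent of $L$,
\[
\rho(\cS)^2\lesssim e(\T\cap B_L(\cS))^2+\sum_{\lambda\in\Lc\cap B_L(\cS)}g_\lambda^2+L^{-2\sigma}e(\T)^2 .
\]
\end{lemma}
\begin{proof}
For $\cS\ne\emptyset$, the $\sigma$-weight $W_\alpha:=D(\alpha,\cS)^{-\sigma}\le1$ equals $1$ on $\cS$ and is at most $L^{-\sigma}$ outside $B_L(\cS)$. The claim follows from \eqref{eq:rho}, Theorem~\ref{thm:weighted}(b), and $\nl g\lesssim e(\T)$.
\end{proof}

The next lemma concerns only $u$ and $f$. Conforming finite elements serve as a tool in its proof.

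\begin{lemma}[summability over descendants]\label{lem:carleson}
Let $\mathbb F(\T)$ consist of the simplices of $\T\in\mathbb T$ and all their descendants. Then $e(\mathbb F(\T))\lesssim e(\T)$.
\end{lemma}
\begin{proof}
Set $\T^0:=\T$ and let $\T^{m+1}$ result from one refinement step with all of $\T^m$ marked. Let $u_m\in S^{k+1}_0(\T^m)$ be the conforming Galerkin solution and $\mu_m$ its standard residual estimator. Reliability, efficiency \cite{Vf}, and the equivalence of global and elementwise best approximation \cite{Ve} show
\begin{equation}\label{eq:conf}
\mu_m\approx\trb{u-u_m}+\osc(\T^m)\approx e(\T^m).
\end{equation}
The estimator reduction \cite[Corollary 3.4]{CKNS} reads $\mu_{m+1}^2\le q_0\mu_m^2+C\trb{u_{m+1}-u_m}^2$ with $q_0<1$. Its sum over $m$ and the Galerkin orthogonality give
\[
\sum_{m\ge0}e(\T^m)^2\lesssim\mu_0^2+\trb{u-u_0}^2\lesssim e(\T)^2 .
\]
Let $\cP_d$ be the partition obtained from $\T$ by $d$ rounds of bisection of all simplices. By (B3), it refines $\T^{\lfloor d/d_0\rfloor}$. Hence \eqref{eq:super} shows $e(\mathbb F(\T))^2=\sum_{d\ge0}e(\cP_d)^2\le d_0\sum_{m\ge0}e(\T^m)^2$.
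\end{proof}

The third lemma is a counterpart of the extended comparison lemma of Diening and Storn \cite{DS} for conforming elements. Their proof uses fractional Sobolev stability of the Ritz projection and a best $N$-term estimate. An estimate of the latter type enters here only for $k=0$.

\begin{lemma}[comparison]\label{lem:cmp}
There exists $0<\varepsilon<1$ with the following property. If $\cR\subset\T\in\mathbb T$ satisfies $e(\T\setminus\cR)\le\varepsilon\,e(\T)$, then some $\M\subset\T$ satisfies $\theta\rho(\T)^2\le\rho(\M)^2$ and $\#\M\lesssim\#\cR$.
\end{lemma}
\begin{proof}
Assume $e(\T)>0$, so that $\cR\ne\emptyset$. Until $\varepsilon$ and $L$ are fixed below, the constants are independent of them. The first task is to find $\Lambda'\subset\Lc$ with
\begin{equation}\label{eq:Lam}
\#\Lambda'\lesssim\varepsilon^{-2}\#\cR\quad\text{and}\quad\sum_{\lambda\in\Lc\setminus\Lambda'}g_\lambda^2\lesssim\varepsilon^2e(\T)^2 .
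\end{equation}
For $k\ge1$, take $\Lambda'=\emptyset$. For $k=0$, split $g=g'+g''$ into the integrals over $\cR$ and over $\T\setminus\cR$. Then \eqref{eq:bessel} gives $\nl{g''}\lesssim\varepsilon\,e(\T)$. A Poincar\'e inequality and \eqref{eq:scale} show
\[
|((1-\Pi_0)f,\varphi_\lambda)_T|\lesssim\osc(T)(h_T/h_\lambda)^{n/2}.
\]
The coarse indices that meet $T$ satisfy $h_\lambda\ge\delta h_T$, and there are $\lesssim1$ of them on each level. A geometric sum gives
\[
\sum_{\lambda\in\Lc}|g'_\lambda|\lesssim\sum_{T\in\cR}\osc(T)\le(\#\cR)^{1/2}e(\T).
\]
Hence $\Lambda':=\{\lambda\in\Lc:\ |g'_\lambda|>\varepsilon^2(\#\cR)^{-1/2}e(\T)\}$ satisfies \eqref{eq:Lam}.

Let $\M$ consist of all $T\in\T$ with $D(\alpha,T)\le L$ for some $\alpha\in\cR\cup\Lambda'$. Then $B_L(\T\setminus\M)$ is disjoint from $\cR\cup\Lambda'$, and Lemma~\ref{lem:loc} shows
\[
\rho(\T\setminus\M)^2\lesssim(\varepsilon^2+L^{-2\sigma})\,e(\T)^2\lesssim(\varepsilon^2+L^{-2\sigma})\,\rho(\T)^2 .
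\]
Fix $\varepsilon$ and $L$ such that $\rho(\T\setminus\M)^2\le(1-\theta)\rho(\T)^2$. The bound on $\#\M$ follows from \eqref{eq:count} and \eqref{eq:Lam}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:instance}]
Abbreviate $e_j:=e(\T_j)$ and $o_j:=\osc(\T_j)^2\le e_j^2$, and let $g^j$ denote the sequence $g$ for the mesh $\T_j$.

\medskip\emph{Step 1} bounds sums of errors. The marking implies $e_j\lesssim\rho_j(\M_j)$. For a sufficiently large $L$, fixed from now on, the last term in Lemma~\ref{lem:loc} is absorbed and
\begin{equation}\label{eq:step}
e_j^2\lesssim e(\T_j\cap B_L(\M_j))^2+\sum_{\lambda\in\Lambda\cap B_L(\M_j)}(g^j_\lambda)^2 .
\end{equation}
Marked simplices are bisected, so the sets $\M_j\subset\mathbb F$ are pairwise disjoint. By \eqref{eq:count}, each $\alpha\in\mathbb F\cup\Lambda$ therefore belongs to at most $C_L$ of the sets $B_L(\M_j)$.

Let $i\le j$ and $k=0$, and let $f_j$ denote the piecewise constant $L^2$ projection of $f$ on $\T_j$. Then \eqref{eq:bessel} on $\T_i$, the Pythagoras theorem, and $h_{\T_j}\le h_{\T_i}$ show
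\[
\nl{g^j-g^i}^2\lesssim\|h_{\T_i}(f_j-f_i)\|^2=o_i-\|h_{\T_i}(f-f_j)\|^2\le o_i-o_j .
\]
The bound $\nl{g^j-g^i}^2\lesssim o_i-o_j$ is trivial for $k\ge1$. Insert $g^j=g^i+(g^j-g^i)$ into \eqref{eq:step} and sum over $j=i,\dots,i+N-1$. Since $\T_j\subset\mathbb F(\T_i)$, this gives
\[
Ne_{i+N}^2\le\sum_{j=i}^{i+N-1}e_j^2\lesssim e(\mathbb F(\T_i))^2+\nl{g^i}^2+N(o_i-o_{i+N}).
\]
Lemma~\ref{lem:carleson} and $\nl{g^i}\lesssim e_i$ provide a constant $C_1$, independent of $i$ and $N$, with
\begin{equation}\label{eq:window}
e_{i+N}^2+C_1o_{i+N}\le\frac{C_1}{N}e_i^2+C_1o_i .
\end{equation}

\medskip\emph{Step 2} proves (a). Choose $N\ge2C_1$ and set $q_1:=(1/2+C_1)/(1+C_1)<1$. Since $o_i\le e_i^2$, the right-hand side of \eqref{eq:window} is at most $q_1(e_i^2+C_1o_i)$. The non-increasing sequence $e_i^2+C_1o_i\approx\err(\T_i)^2$ thus contracts by the factor $q_1$ every $N$ steps.

\medskip\emph{Step 3} proves (b). Let $\varepsilon$ be as in Lemma~\ref{lem:cmp}. By (a), there is a new integer $N\approx1$ with $e_{j+N}\le\varepsilon e_j/2$ for all $j$. Suppose that a partition $\cP$ satisfies $e(\cP)<\varepsilon e_\ell/2$. For $j<\ell$, define
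\[
\cR_j:=\{T\in\T_j\setminus\T_{j+N}:\ T\text{ is bisected in the construction of }\cP\}.
\]
Any $T\in\T_j\setminus\cR_j$ belongs to $\T_{j+N}$ or is contained in a simplex of $\cP$. As in the lower diamond estimate of \cite{DKS}, this and \eqref{eq:super} imply
\[
e(\T_j\setminus\cR_j)^2\le e_{j+N}^2+e(\cP)^2\le\varepsilon^2e_j^2 .
\]
Lemma~\ref{lem:cmp} and the minimality in the marking step show $\#\M_j\lesssim\#\cR_j$.

A simplex $T$ can belong to $\cR_j$ only for the last $N$ levels $j$ with $T\in\T_j$. Exactly $\#\cP-\#\T_0$ simplices are bisected in the construction of $\cP$. Therefore (B2) provides
\[
\#\T_\ell-\#\T_0\lesssim\sum_{j<\ell}\#\cR_j\le N(\#\cP-\#\T_0).
\]
Moreover $\#\cP>\#\T_0$, because $e(\cP)<e_\ell\le e_0$. For a sufficiently large $C$, the partition $\cP$ thus violates the cardinality condition in (b). Consequently, every partition with that condition satisfies $\err(\T_\ell)\lesssim e_\ell\le2e(\cP)/\varepsilon$.
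\end{proof}

\begin{remark}[conforming elements]
Step 3 also applies to the conforming method in $S^{k+1}_0(\T)$ with its residual estimator $\mu$, any $\theta<1$, and $\cP\in\mathbb T$. In this case \eqref{eq:conf} holds on every mesh and (a) is known \cite{CKNS}. By \cite{DS}, $\#\M_j\lesssim\#\T_\star-\#\T_j$ for any refinement $\T_\star\in\mathbb T$ of $\T_j$ that reduces $\mu$ by a sufficiently small fixed factor.

Let $\T_\star$ be the finest common coarsening of $\T_{j+N}$ and the overlay of $\T_j$ and $\cP$. It is regular, because its coarsest regular refinement is again a coarsening of both meshes. Each of its simplices belongs to one of the two, so $e(\T_\star)^2\le e_{j+N}^2+e(\cP)^2$. The number $\#\T_\star-\#\T_j$ counts the simplices that are bisected both in the steps $j,\dots,j+N-1$ and in the construction of $\cP$. The sum of these numbers over $j$ is at most $N(\#\cP-\#\T_0)$. Hence the standard conforming algorithm with D\"orfler marking is instance optimal in any dimension.
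\end{remark}

\subsection{Conclusion}
Theorem~\ref{thm:weighted} extends the global error control of \cite{BCGT} to weighted norms. Theorem~\ref{thm:instance} proves the optimal rates observed there, in the stronger form of instance optimality and for all $0<\theta<1$. The exponent $\sigma$ and the constants are not explicit and may depend on $k$ and $\Omega$. The computable guaranteed upper bounds of \cite{BCGT,CF} are therefore complemented and not sharpened. Robustness of the two theorems in $k$ and their extension to polytopal meshes remain open.

\end{document}
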